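# $3d$ parity indicator of interacting insulators as the charge at the inversion center

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $\mathbb Z_4$ parity indicator of $3d$ insulators with inversion and time-reversal symmetry, which detects higher-order topological insulators such as bismuth, is stable under short-range interactions of any strength. It extends to an index of all symmetric invertible states, given by a charge localized at the fixed point of the inversion. A non-zero indicator excludes symmetric invertible surfaces. Applied to periodic systems, the index determines exactly which band insulators become equivalent when interactions are allowed.

## 1. Introduction

For a time-reversal invariant crystal with an inversion center, the strong Fu-Kane-Mele invariant is a product of parities of the valence states at the eight time-reversal invariant momenta (TRIM) [1]. These parities carry more information. They define an indicator with values in $\mathbb Z_4\times\mathbb Z_2^3$ [2], whose $\mathbb Z_4$ component reduces modulo 2 to the strong invariant. The value 2 signals a higher-order topological insulator with helical hinge modes [3, 4], and is realized in bismuth [5]. Such an insulator may have all its Fu-Kane-Mele invariants trivial.

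Parities of Bloch states lose their meaning for interacting electrons, and interactions can merge distinct free phases [6]. It is therefore a basic question whether the indicator still separates phases. A positive answer is expected from dimensional reduction and effective theories [7, 8, 9]. Many-body substitutes for the parities have been proposed using Green's functions [10], partial inversion [11] and, in $2d$, real-space invariants [12]. Rigorous many-body indices exist for chains [13, 14], for the Hall conductance [15] and for the $2d$ Fu-Kane-Mele invariant [16]. To our knowledge, stability has not been proved for any $3d$ higher-order topological insulator. We prove it here for all those detected by the $\mathbb Z_4$ indicator.

We share the theme of localization at fixed points with Gawędzki [17]. He evaluated a Wess-Zumino amplitude on the Brillouin torus by cutting the torus into two halves exchanged by an involution. All local contributions cancel except those at the fixed points. A similar localization occurs here in position space, with inversion as the involution and electric charge in place of the action. We put the state on half of space, the cone $\mathbb R^3/\pm1$, and subtract from its charge one half of the charge of the whole space. The two cancel away from the fixed point, and Kramers' theorem fixes the remainder modulo 2. The use of Kramers' theorem on a quotient goes back, for free actions, to [18]. Charges of crystalline defects were used as invariants in [19, 20]. The main work is to show that an interacting state can be put on the cone in an essentially unique way.

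Sec. 2 states the result. Sec. 3 constructs the local maps used to extend and compare states, and Sec. 4 shows that the index is well defined. In Sec. 5 we evaluate it for free fermions and classify band insulators up to interactions.

## 2. Statements of the main result

Let $X=-X$ be an infinite subset of $\mathbb R^3$ and $\mathfrak h=\bigoplus_{x\in X}\mathfrak h_x$ a one-particle space, with $\mathfrak h_x\neq0$ and a bounded number of orbitals per unit ball. Inversion is a unitary $I$ and time reversal is an antiunitary $\theta$, with
$$I\mathfrak h_x=\mathfrak h_{-x},\qquad \theta\mathfrak h_x=\mathfrak h_x,\qquad I^2=1,\qquad\theta^2=-1,\qquad I\theta=\theta I. \tag{2.1}$$
No periodicity is assumed.

Let $\mathcal A$ be the CAR algebra over $\mathfrak h$ and $\mathcal A_Y$ the subalgebra of a region $Y$. We write $Q_{\le L}$ for the number of electrons in $|x|\le L$ and $\gamma_\phi$ for the $U(1)$ automorphisms generated by the particle number. The maps $I$ and $\theta$ induce an automorphism $\iota$ and an antilinear automorphism $\tau$, with $\tau^2=\gamma_\pi$. "Even" means invariant under $\gamma_\pi$. A state is *symmetric* if
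$$\omega\circ\gamma_\phi=\omega\circ\iota=\overline{\omega\circ\tau}=\omega .$$
The norm of a functional restricted to $\mathcal A_Y$ is denoted by $\|\cdot\|_Y$, and $O(L^{-\infty})$ means decay faster than every power. Tensor products are graded.

A *local evolution* is an automorphism generated in unit time by even self-adjoint terms $\Phi_t(Y)\in\mathcal A_Y$, piecewise continuous in $t$, with $Y$ finite and
$$\sup_{t,x}\sum_{Y\ni x}(1+\operatorname{diam}Y)^s\,\|\Phi_t(Y)\|\le C_s<\infty\qquad\text{for all }s. \tag{2.2}$$
It is *symmetric* if $\gamma_\phi\Phi_t(Y)=\Phi_t(Y)$, $\iota\Phi_t(Y)=\Phi_t(-Y)$ and $\tau\Phi_t(Y)=-\Phi_t(Y)$. Quasi-adiabatic continuation along a symmetric gapped path of Hamiltonians is an evolution of this kind [21, 22]. As in [16], we use such evolutions to define phases.

A state $\omega$ is *invertible* if
$$\omega\otimes\omega'=\omega_0\circ\alpha, \tag{2.3}$$
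where $\omega'$ is an even state of an auxiliary fermion system of bounded density, $\omega_0$ is a product of even pure one-site states, and $\alpha$ is a local evolution. No symmetry is required of $\omega'$, $\omega_0$ or $\alpha$. A family of states is *uniformly invertible* if the density bound and the constants $C_s$ can be chosen in common. Invertible states are pure, and invertibility is preserved by stacking and by local evolutions.

Two classes of examples will be needed.

A *molecular state* is a product of even pure states over an inversion-invariant partition of $X$ into finite sets of bounded diameter. This includes product states, and also all even pure states that are empty outside a bounded region.

A *free state* is the quasi-free state $\omega_P$ of a projector $P$ that commutes with $I$ and $\theta$ and has $\|P_{xy}\|=O(|x-y|^{-\infty})$. It is invertible, because the rotation $\exp\frac\pi2\left(\begin{smallmatrix}0&-P\\P&0\end{smallmatrix}\right)$ carries $P\oplus(1-P)$ to $0\oplus1$. We set $\operatorname{Tr}(PI)=\sum_x\operatorname{tr}(PI)_{xx}$, an absolutely convergent sum.

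A free state is a *band insulator* if $P$ and $\theta$ commute with translations $t_a$, $a\in\mathbb Z^3$, such that $It_aI=t_{-a}$. Let $\nu$ be the number of valence bands and $n^\pm_K$ the number of valence states of parity $\pm$ at a TRIM $K$. These numbers are even, so
$$\mu=\frac14\sum_{K}(n_K^+-n_K^-)=2\nu-\frac12\sum_Kn_K^- \tag{2.4}$$
is an integer. Up to a sign convention, the $\mathbb Z_4$ indicator is $\mu$ modulo 4.

**Theorem.** *There is a map $\omega\mapsto\kappa(\omega)\in U(1)$, defined on all symmetric invertible states, with the following properties.*

*(a) It is multiplicative under stacking and invariant under symmetric local evolutions.*

*(b) It equals $\pm1$ on symmetric molecular states.*

*(c) On free states and, respectively, on band insulators,*
$$\kappa(\omega_P)=\exp\Big[\frac{i\pi}2\operatorname{Tr}(PI)\Big],\qquad \kappa(\omega_P)=\exp\Big[\frac{i\pi}4\,\mu\Big]. \tag{2.5}$$

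*(d) If $\omega_j$ is a uniformly invertible sequence of symmetric states converging to $\omega$ on local observables, then $\kappa(\omega_j)\to\kappa(\omega)$.*

For a band insulator, $\kappa^2=i^{\mu}$ is the $\mathbb Z_4$ indicator. By [1], $\kappa^4$ is the strong Fu-Kane-Mele sign, so $\kappa$ is a fourth root of the Chern-Simons amplitude considered in [17]. The Theorem has the following immediate consequence.

**Corollary.** *Let $\omega$ be a symmetric invertible state with $\kappa(\omega)\neq\pm1$, for example a band insulator with $\mu\not\equiv0$ modulo 4.*

1. *No symmetric local evolution connects $\omega$ to a molecular state, even after stacking with a symmetric molecular state.*
2. *There is no uniformly invertible sequence of symmetric finite samples, i.e. of states empty outside bounded regions, that converges locally to $\omega$.*

The second statement is the interacting form of the protection of hinge modes. It holds for samples of any inversion-symmetric shape. It leaves room for topologically ordered surfaces such as those of [23].

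**Remark.** Omitting every step that involves $\tau$ gives the same theorem without time reversal, with the index $\exp[i\pi\operatorname{Tr}(PI)]$ on free states. This equals $\pm i$ for inversion-symmetric axion insulators, to which the Corollary therefore applies as well.

We now define $\kappa$. The space $\mathfrak h^+=\{v\in\mathfrak h: Iv=v\}$ decomposes over the sites $X/\pm1$ of the cone $\mathbb R^3/\pm1$. Its CAR algebra $\mathcal A^+$ carries $\gamma_\phi$, $\tau$ and charge operators $Q^+_{\le L}$.

A ball $b=b(x,r)$ with $x\neq0$ and $r\le|x|/2$ projects isometrically to the cone, and $v\mapsto(v+Iv)/\sqrt2$ identifies $\mathcal A_b$ with $\mathcal A^+_b$. Thus $\omega$ defines a state $\omega_b$ on $\mathcal A_b^+$. The lift $-b$ gives the same state, because $\omega\circ\iota=\omega$.

Put $b_x=b(x,|x|/10)$. A state $\rho$ of $\mathcal A^+$ is *asymptotic to* $\omega$ if
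$$\|\rho-\omega_{b_x}\|_{b_x}=O(|x|^{-\infty}). \tag{2.6}$$
In that case the contributions of distant sites cancel in
$$q(\rho)=\lim_{L\to\infty}\Big[\rho(Q^+_{\le L})-\tfrac12\,\omega(Q_{\le L})\Big], \tag{2.7}$$
and the limit exists. Call $\rho$ a *cone state* for $\omega$ if it is asymptotic to $\omega$, pure, and invariant under $\gamma_\phi$ and $\tau$. The Theorem rests on the following result.

**Proposition 1.** *Every symmetric invertible state has a cone state. If $\rho$ and $\sigma$ are two cone states for $\omega$, then $q(\sigma)-q(\rho)\in2\mathbb Z$.*

We may then set
$$\kappa(\omega)=\exp[i\pi q(\rho)]. \tag{2.8}$$
Property (d) is proved in Sec. 4, property (c) in Sec. 5, and properties (a) and (b) in the Appendix.

## 3. Local repair maps

Fix $\omega$ and the data in (2.3). Since $\alpha$ need not commute with inversion, it does not descend to the cone. We use it only inside balls. Related local constructions of global states appear in [24, 25]. All estimates in this section depend only on the density bound and the constants $C_s$.

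Write $Y^r$ for the $r$-neighborhood of $Y$, and $\alpha_W$ for the evolution generated by the terms contained in $W$. The Lieb-Robinson bounds for fermions [22] give a function $f(r)=O(r^{-\infty})$ such that
$$\big\|\alpha_W^{\pm1}(A)-\alpha_{W\cap Y^r}^{\pm1}(A)\big\|\le|Y|\,f(r)\,\|A\| \tag{3.1}$$
for $A$ supported on $Y$, where $|Y|$ counts sites. The set $W$ may be the whole space. The bound remains true if $A$ also involves *spectator* fermions, on which the interaction does not act.

We also use partial evaluation in an even state $\varphi$ of finitely many modes. This is the unital positive contraction $CC'\mapsto\varphi(C)C'$, where $C$ involves those modes and $C'$ the others.

**Lemma 1.** *Let $B$ be a ball of radius at most $L$, let $\ell=\sqrt L$ and $W=B^{2\ell}$. There are a unital positive contraction $\mathcal R_B$, acting only on $W$ and defined with arbitrary spectators, and an operator $E_B\ge0$ in $\mathcal A_W$, such that:*

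*(i) if $A$ is supported in $Y$, then $\mathcal R_B(A)$ lies within $O(L^{-\infty})\|A\|$ of an operator of norm at most $\|A\|$ supported in*
$$(Y\setminus W)\cup\big((Y\cap W)\setminus B\big)^{2\ell}; \tag{3.2}$$

*(ii) $\|\rho\circ\mathcal R_B-\rho\|\le4\sqrt{\rho(E_B)}$ for every state $\rho$;*

*(iii) $E_B$ is invariant under $\gamma_\phi$ and $\tau$, with $\|E_B\|=O(L^3)$ and $\omega(E_B)=O(L^{-\infty})$.*

**Proof of Lemma 1.** Adjoin the auxiliary fermions in $W$, and let $\mathbb E'$ be their partial evaluation in $\omega'$. Put $D=B^\ell$. Let $\mathbb E_D$ be the partial evaluation of all modes in $D$ in $\omega_0$, and let $\Pi$ be the support projector of the pure state $\omega_0|_D$. Define
$$\mathcal R_B=\mathbb E'\circ\alpha_W^{-1}\circ\mathbb E_D\circ\alpha_W,\qquad E_0=\mathbb E'\big(\alpha_W^{-1}(1-\Pi)\big).$$

By (3.1), up to an error $O(L^{-\infty})\|A\|$, each of $\alpha_W^{\pm1}$ enlarges the part of the support inside $W$ by at most $\ell$. In between, $\mathbb E_D$ removes $D$, which contains $(Y\cap B)^\ell$. This gives (i).

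Put $\tilde\rho=\rho\circ\mathbb E'\circ\alpha_W^{-1}$ and $C=\alpha_W(A)$. Then
$$\rho(A)=\tilde\rho(C),\qquad\rho(\mathcal R_BA)=\tilde\rho(\mathbb E_DC),\qquad\tilde\rho(1-\Pi)=\rho(E_0).$$
By the Cauchy-Schwarz inequality, $|\tilde\rho(C)-\tilde\rho(\Pi C\Pi)|\le2\sqrt{\rho(E_0)}\,\|C\|$, and the same holds for $\mathbb E_DC$. Since $\Pi C\Pi=\Pi\,\mathbb E_D(C)\,\Pi$, we obtain (ii) with $E_0$ in place of $E_B$.

By (2.3), the expectation of $\alpha^{-1}(1-\Pi)$ in $\omega\otimes\omega'$ vanishes. Hence $\omega(E_0)\le|D|f(\ell)=O(L^{-\infty})$ by (3.1). Let $M=O(L^3)$ be the number of orbitals in $W$, and set
$$E_B=\sum_{j=0}^{M}\gamma_{2\pi j/(M+1)}\big(E_0+\tau E_0\big)\ \ge\ E_0 .$$
Operators in $\mathcal A_W$ change the charge by at most $M$, so $E_B$ is invariant under all $\gamma_\phi$. It is $\tau$-invariant because $E_0$ is even. The symmetry of $\omega$ gives the bound in (iii). ∎

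We now cover the cone with such maps. Fix balls $B_1,\dots,B_m$ of radius $1/100$, centered in the shell $1\le|x|\le2$, such that the concentric balls of half the radius cover this shell. Put $\ell_k=2^{k/2}$. Choose $k_0\geq1$ so large that
$$6m\,\ell_{k+1}<2^k/200\qquad\text{for }k\ge k_0, \tag{3.3}$$
and that $\mathfrak h^+$ has an orbital in $|x|\le2^{k_0-1}$.

For $k\ge k_0$, apply Lemma 1 to $2^kB_j$ with $L=2^k$. The corresponding set $W$ has radius at most $2^k/50$, so the maps and operators may be transported to the cone, whose other sites are spectators. Call them $\mathcal R_{k,j}$ and $E_{k,j}$. For $n\ge k_0$ define
$$E_k=\sum_{j}E_{k,j},\qquad\mathcal R_n=\lim_{N\to\infty}\mathcal R_{n,1}\circ\dots\circ\mathcal R_{n,m}\circ\mathcal R_{n+1,1}\circ\dots\circ\mathcal R_{N,m}.$$
On a local observable the distant factors act first, and trivially, so the sequence is eventually constant. Thus $\mathcal R_n$ is a unital positive contraction of $\mathcal A^+$.

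**Lemma 2.** *Let $L=2^n$.*

*(i) $\mathcal R_n(A)=A$ if $A$ is supported in $|x|\le L/2$. In general, $\mathcal R_n(A)$ lies within $O(L^{-\infty})\|A\|$ of an operator of norm at most $\|A\|$ supported in $|x|\le2L$. This operator is a scalar if $A$ is supported in $|x|\ge L$.*

*(ii) If $A$ is supported in $b_x$ and $|x|\ge2L$, then $\|\mathcal R_n(A)-\omega_{b_x}(A)\|=O(|x|^{-\infty})\|A\|$.*

*(iii) $\|\rho\circ\mathcal R_n-\rho\|\le4m\sum_{k\ge n}\sqrt{\rho(E_k)}$ for every state $\rho$.*

**Proof of Lemma 2.** The maps of scale $k$ act within $0.98\cdot2^k\le|x|\le2.02\cdot2^k$, which gives the first claim.

For the rest of (i), take $A$ local and apply Lemma 1(i) to the successive factors. The errors add up to $O(L^{-\infty})\|A\|$. By (3.2), a factor erases the points of the support that lie in its ball, spreads the other points of its set $W$ by at most $2\ell_k$, and leaves all remaining points in place.

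Consider the points descending from a point $y$ of the original support with $2^k\le|y|\le2^{k+1}$ and $k\ge n$. While they stay within $2^k/200$ of $y$, they can be moved only by the at most $3m$ factors of scales $k-1$, $k$ and $k+1$. By (3.3), they therefore always stay that close. Some ball $2^kB_j$ contains $y$ in its concentric half, so all of them are erased when $\mathcal R_{k,j}$ acts. Points with $|y|<L$ are moved only by factors of scale $n$ and stay in $|x|\le2L$. This proves (i).

In (ii), the same argument shows that all approximating operators are supported in $b(x,|x|/9)$ and that the last one is a scalar. Only a bounded number of factors act on them non-trivially. These factors have scale $2^k$ comparable to $|x|$ and act inside $b'=b(x,|x|/2)$. By Lemma 1(ii) and (iii), each changes expectations in $\omega_{b'}$ by $O(|x|^{-\infty})\|A\|$. Hence the scalar equals $\omega_{b_x}(A)$ up to such an error.

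Finally, (iii) follows from Lemma 1(ii) by a telescopic sum. ∎

We deduce that $\rho$ is asymptotic to $\omega$ if and only if
$$\rho(E_k)=O\big((2^k)^{-\infty}\big). \tag{3.4}$$
Indeed, (2.6) implies (3.4) by Lemma 1(iii), and for this it suffices to know (2.6) on the smaller balls $b(x,|x|/20)$. The converse follows from Lemma 2(ii) and (iii), with $2^{n+1}\le|x|<2^{n+2}$.

Combining parts (i) and (iii) of Lemma 2, we also obtain, for any two states $\rho,\sigma$ asymptotic to $\omega$,
$$\|\rho-\sigma\|_{|x|\ge L}=O(L^{-\infty}),\qquad\|\rho-\sigma\|\le\|\rho-\sigma\|_{|x|\le L}+O(L^{-\infty}). \tag{3.5}$$
These estimates are uniform over states obeying a common bound in (3.4).

## 4. Proof of Proposition 1

We first compare the charges of asymptotic states, in the spirit of the flux insertion arguments of [15, 16]. For a pure $U(1)$-invariant state $\rho$ with GNS triple $(\pi,\mathcal H,\Omega)$, define $\hat Q$ by $e^{i\phi\hat Q}\pi(A)\Omega=\pi(\gamma_\phi A)\Omega$. Its spectrum consists of integers.

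**Lemma 3.** *Let $\rho$ and $\sigma$ be pure, $U(1)$-invariant and asymptotic to $\omega$. Then $\sigma$ is the state of a unit vector $v$ in the GNS space of $\rho$, and*
$$\hat Qv=\big(q(\sigma)-q(\rho)\big)\,v .$$

**Proof of Lemma 3.** The algebra $\mathcal M_L=\mathcal A^+_{|x|\le L}$ is a full matrix algebra. The even part of its relative commutant $\mathcal M_L^c$ is the even part of $\mathcal A^+_{|x|>L}$. Both states are even, so (3.5) gives
$$\big\|(\rho-\sigma)|_{\mathcal M_L^c}\big\|=O(L^{-\infty}). \tag{4.1}$$
By Powers' criterion [26], two factor states of a UHF algebra are quasi-equivalent if this norm tends to zero. As $\rho$ and $\sigma$ are pure, $\sigma$ is given by a vector $v\in\mathcal H$. Its $U(1)$-invariance and the irreducibility of $\pi$ imply that $\hat Qv=cv$ for an integer $c$.

The unitary $V_\phi=e^{i\phi\hat Q}\,\pi(e^{-i\phi Q^+_{\le L}})$ commutes with $\pi(\mathcal M_L)$, so it belongs to $\pi(\mathcal M_L^c)''$. By (4.1) and Kaplansky's density theorem, its expectations in $v$ and $\Omega$ differ by $O(L^{-\infty})$. Thus, uniformly in $\phi$,
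$$e^{ic\phi}\,\sigma\big(e^{-i\phi Q^+_{\le L}}\big)-\rho\big(e^{-i\phi Q^+_{\le L}}\big)=O(L^{-\infty}).$$
The left side is a trigonometric polynomial of degree $O(L^3)$. By Bernstein's inequality, its derivative at $\phi=0$ is also $O(L^{-\infty})$. Therefore $\sigma(Q^+_{\le L})-\rho(Q^+_{\le L})\to c$. ∎

**Uniqueness modulo 2.** Let $\rho$ and $\sigma$ be cone states, and take $v$ from Lemma 3. The formula $\hat T\pi(A)\Omega=\pi(\tau A)\Omega$ defines an antiunitary with $\hat T^2=e^{i\pi\hat Q}$. Since $\sigma$ is $\tau$-invariant, $\hat Tv$ is a multiple of $v$ by a phase. Antilinearity gives $\hat T^2v=v$, so $q(\sigma)-q(\rho)$ is even.

**Existence.** We construct a pure asymptotic state and then impose the two symmetries in turn.

Let $\sigma_0$ be any state composed with $\mathcal R_{k_0}$. By Lemma 2(ii), it is asymptotic to $\omega$. Hence $\sigma_0(E_k)\le\eta_k$ for positive numbers $\eta_k=O((2^k)^{-\infty})$ that depend only on the bounds of Sec. 3. Define
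$$F(\rho)=\sum_{k\ge k_0}2^{-k}\,\rho(E_k)/\eta_k\ \in[0,\infty].$$
Then $F(\sigma_0)\le1$, and every state with finite $F$ satisfies (3.4). The functional $F$ is affine, weak\* lower semicontinuous, and invariant under $\gamma_\phi$ and $\tau$. Its minimizers form a non-empty compact face of the state space. By the Krein-Milman theorem, there is a pure state $\rho_1$ with $F(\rho_1)\le1$.

The second estimate in (3.5) shows that $\phi\mapsto\rho_1\circ\gamma_\phi$ is norm continuous. Pure states at distance less than 2 are unitarily equivalent [27]. So all $\rho_1\circ\gamma_\phi$ are vector states in the GNS representation of $\rho_1$, and each $\gamma_\phi$ is unitarily implemented there. Their average over $\phi$ is given by a density matrix $\varrho$, and has $F\le1$.

Fix $\phi_0$ with $\phi_0/2\pi$ irrational. A unitary implementing $\gamma_{\phi_0}$ commutes with $\varrho$. Since the eigenspaces of $\varrho$ with non-zero eigenvalue are finite-dimensional, $\varrho$ is a mixture of eigenvectors of this unitary. Their states are invariant under $\gamma_{\phi_0}$, hence under all $\gamma_\phi$. One of them, $\rho_2$, has $F(\rho_2)\le1$.

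Let $(\pi,\mathcal H,\Omega)$ now be the GNS triple of $\rho_2$. The state $\overline{\rho_2\circ\tau}$ is pure, $U(1)$-invariant and asymptotic to $\omega$, and has the same $q$ as $\rho_2$. By Lemma 3, it is given by a vector $\Omega'$ with $\hat Q\Omega'=0$. Therefore
$$\hat T\pi(A)\Omega=\pi(\tau A)\Omega'$$
defines an antiunitary that implements $\tau$ and preserves each eigenspace of $\hat Q$. Its square implements $\gamma_\pi$, so $\hat T^2=\lambda e^{i\pi\hat Q}$. As $\hat T$ commutes with its square, $\lambda=\pm1$.

If $\lambda=1$, put $u=\Omega$. If $\lambda=-1$, let $a$ annihilate an orbital in $|x|\le2^{k_0-1}$. One of $\pi(a)\Omega$ and $\pi(a^*)\Omega$ has squared norm at least $1/2$; let $u$ be that vector, normalized. Since $a$ and $a^*$ commute with every $E_k$, in both cases the state of $u$ has $F\le2$. Moreover, $u$ has definite charge and $\hat T^2u=u$.

The vectors $u+\hat Tu$ and $i(u-\hat Tu)$ are fixed by $\hat T$ and have definite charge. One of them has squared norm at least 2. It defines a cone state $\rho$ with
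$$F(\rho)\le4. \tag{4.2}$$
This completes the proof of Proposition 1. ∎

**Proof of property (d).** Choose cone states $\rho_j$ for $\omega_j$ satisfying (4.2). By uniform invertibility, (2.6) and (3.4) hold uniformly in $j$. Pass to a weak\* convergent subsequence, with limit $\rho$. This state is asymptotic to $\omega$ and invariant under $\gamma_\phi$ and $\tau$. By dominated convergence in (2.7), $q(\rho_j)\to q(\rho)$. It remains to show that $\rho$ is pure.

Suppose $\rho=\frac12(\rho'+\rho'')$, and let $\mathcal R^j_n$ be the maps built for $\omega_j$. With $L=2^n$, Lemma 2(i) and (iii) give
$$\|\rho\circ\mathcal R_n^j-\rho_j\|\le\|\rho-\rho_j\|_{|x|\le2L}+O(L^{-\infty})=:\delta .$$
If the mean of two states lies within $\delta$ of a pure state, then each lies within $O(\sqrt\delta)$ of it. This follows by evaluating them on the support projector of the pure state in the bidual. Hence
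$$\|\rho'\circ\mathcal R_n^j-\rho''\circ\mathcal R^j_n\|=O(\sqrt\delta).$$
But $\mathcal R_n^j$ fixes all observables in $|x|\le L/2$. Letting first $j\to\infty$ and then $n\to\infty$, we obtain $\rho'=\rho''$.

So $\rho$ is a cone state, and $\kappa(\omega_j)\to\kappa(\omega)$ along the subsequence. Since every subsequence contains such a subsequence, the whole sequence converges. ∎

## 5. Parities at the TRIM and the classification of band insulators

**Proof of property (c).** Let $\rho$ be the quasi-free state of $\mathcal A^+$ defined by the projector $P|_{\mathfrak h^+}$. It is pure and invariant under $\gamma_\phi$ and $\tau$.

On $b=b_x$, its one-particle density matrix is $1_b(P+PI)1_b$. This differs from that of $\omega_b$ by $O(|x|^{-\infty})$. Quasi-free states on $M$ orbitals with density matrices $S,S'$ are at distance $O(\sqrt{M\|S-S'\|})$, as one sees by purifying them to Slater determinants [28]. Hence $\rho$ is a cone state. Its excess charge is
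$$q(\rho)=\lim_{L\to\infty}\operatorname{Tr}\Big[1_{|x|\le L}\Big(P\,\frac{1+I}2-\frac P2\Big)\Big]=\frac12\operatorname{Tr}(PI).$$
This proves the first formula in (2.5). The trace on the right is known as a one-particle marker of crystalline topology [29].

A band insulator has eight classes of inversion centers $p\in\{0,\frac12\}^3$, with inversions $I_p=t_{2p}I$. In the Bloch representation, $t_a=e^{-ik\cdot a}$ and $(If)(k)=\mathcal I(k)f(-k)$. Poisson summation localizes the trace at the fixed points of $k\mapsto-k$:
$$\operatorname{Tr}(PI_p)=\sum_{a\in\mathbb Z^3}\int\frac{d^3k}{(2\pi)^3}\,e^{2ik\cdot(a-p)}\operatorname{tr}\big[P(k)\mathcal I(k)\big]=\frac{\mu_p}2,$$
where
$$\mu_p=\frac14\sum_Ke^{2iK\cdot p}\,(n_K^+-n_K^-). \tag{5.1}$$
For $p=0$ this gives the second formula in (2.5). ∎

Applying the Theorem at each center gives eight many-body invariants $\kappa_p=e^{i\pi\mu_p/4}$. Their squares contain the whole indicator of [2]. For example, if $p=(\frac12,0,0)$, then
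$$\kappa_0^2/\kappa_p^2=\prod_{K_1=\pi}(-1)^{n_K^-/2}$$
is a weak index.

Together with $\nu$, the $\kappa_p$ are complete for band insulators. Call two band insulators *stably equivalent* if they are related by a periodic symmetric local evolution, after adding empty orbitals and stacking both with the same periodic symmetric product state.

**Proposition 2.** *Two band insulators are stably equivalent if and only if they have the same $\nu$ and the same eight numbers $\mu_p$ modulo 8. Interactions thus reduce the group $\mathbb Z^9$ of formal differences of band insulators to*
$$\mathbb Z\times\mathbb Z_8\times\mathbb Z_4^3\times\mathbb Z_2^3 .$$

**Proof.** A charge-conserving local evolution changes the charge in a ball of radius $L$ by $O(L^2)$, so it preserves $\nu$. The Theorem gives the necessity of the other conditions.

Suppose first that $P$ and $P'$ have equal $\nu$ and equal $\mu_p$. By (5.1), they have equal $n_K^\pm$. The map $J=I\theta$ is a quaternionic structure on each fiber of the two valence bundles. The unitary maps between corresponding fibers that commute with $J$ form a copy of $Sp(\nu/2)$, which is 2-connected.

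At each TRIM, choose such a map commuting also with $I$. Take a cell decomposition of the torus invariant under $k\mapsto-k$, with the TRIM as vertices and all other cells permuted freely. The cells have dimension at most 3, so our maps extend equivariantly over all of them.

After equivariant smoothing, we obtain a periodic, rapidly decaying partial isometry $V$ from the range of $P$ to that of $P'$, commuting with $I$ and $\theta$. The rotation $\exp\frac\pi2(V-V^*)$ carries $P\oplus0$ to $0\oplus P'$. Its second quantization is a periodic symmetric local evolution.

Next, let $A_p^\pm$ be the atomic insulator with one Kramers pair on each site of $p+\mathbb Z^3$, with $I_p=\pm1$ on the pair at $p$. It has $\nu=2$ and $\mu_{p'}=\pm4\delta_{pp'}$. On each site, let $b_\pm^*=a^*(v_\pm)a^*(\theta v_\pm)$ create the corresponding pair. These operators are $\tau$-invariant and do not see the sign of the parity. The on-site interaction
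$$\tfrac{i\pi}2\,(b_+^*b_--b_-^*b_+)$$
therefore generates a symmetric evolution taking $A_p^+$ to $A_p^-$.

If $\mu_p(P)-\mu_p(P')=8r_p$, stack $P$ with $|r_p|$ copies of $A_p^{-\operatorname{sgn}r_p}$, and $P'$ with $|r_p|$ copies of $A_p^{\operatorname{sgn}r_p}$, for every $p$. The results have equal $\nu$ and $\mu_p$, so they are equivalent by the first step. The two added atomic insulators are equivalent by the second step. This proves sufficiency.

Without interactions, the first step shows that the nine integers $\nu/2$ and $n_K^-/2$ are complete invariants. Formal differences realize all their values, because a four-band lattice Dirac model can invert one Kramers pair at any single TRIM. The additional relations $A_p^+\sim A_p^-$ are the columns of the $8\times8$ matrix
$$\big(e^{2iK\cdot p}\big)=\begin{pmatrix}1&1\\1&-1\end{pmatrix}^{\otimes3}.$$
Its Smith normal form has the entries of $\operatorname{diag}(1,2)^{\otimes3}$, namely $1,2,2,2,4,4,4,8$. This gives the stated group. ∎

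## 6. Conclusions

The $\mathbb Z_4$ parity indicator extends to symmetric invertible states of interacting electrons, without any periodicity. The extension is a charge that localizes at the inversion center and, for band insulators, at the eight TRIM. It shows that the higher-order insulators with indicator 2 are distinct from all molecular insulators and admit no symmetric invertible surface. For band insulators, it determines exactly how much of the parity data survives interactions.

We have not shown that $\kappa^8=1$ for every invertible state, nor that our invariants separate invertible phases containing no band insulator. The argument also uses that the fixed point is isolated. Phases protected only by a mirror or a rotation axis would require control of the state along a fixed plane or line.

## Appendix

We prove properties (a) and (b) of the Theorem.

If $\rho_1,\rho_2$ are cone states for $\omega_1,\omega_2$, then $\rho_1\otimes\rho_2$ is a cone state for $\omega_1\otimes\omega_2$, and the excess charges add. So $\kappa$ is multiplicative.

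Let $\beta_t$ be a symmetric local evolution generated by $\Phi_t$. Keep the terms $\Phi_t(Y)$ for which $Y$ lies in some ball $b_x$, $x\ne0$. Each pair $Y,-Y$ defines a single term on the cone. These terms satisfy (2.2) and generate an evolution $\beta_t^+$ commuting with $\gamma_\phi$ and $\tau$. Inside each $b_x$, the two interactions agree.

Let $\rho$ be a cone state for $\omega$, and put $\rho_t=\rho\circ\beta_t^+$ and $\omega_t=\omega\circ\beta_t$. Apply (3.1) to both evolutions. It shows that $\rho_t$ and $\omega_t$ agree on $b(x,|x|/20)$ up to $O(|x|^{-\infty})$, uniformly in $t$. By the criterion (3.4), $\rho_t$ is a cone state for $\omega_t$.

Now consider
$$\frac{d}{dt}\Big[\rho_t(Q^+_{\le L})-\tfrac12\,\omega_t(Q_{\le L})\Big].$$
By charge conservation, only terms meeting both $|x|\le L$ and $|x|>L$ contribute. By (2.2), those of diameter greater than $\sqrt L$ contribute $O(L^{-\infty})$ in total. The others come in pairs $Y,-Y$, with equal contributions to the second expectation. Each pair gives one term on the cone, whose contribution is the same as that of $Y$ up to $O(L^{-\infty})\|\Phi_t(Y)\|$. Because of the factor $\frac12$, these contributions cancel. The derivative is thus $O(L^{-\infty})$, uniformly in $t$, and $q(\rho_t)$ is constant. This proves (a).

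Finally, let $\omega$ be a symmetric molecular state. Each of its factors is pure and invariant under $\gamma_\phi$ and $\tau$, so it has a definite charge, which is even by Kramers' theorem. All but finitely many molecules come in distant pairs $Y,-Y$. Put the corresponding factor on the image of each such pair in the cone, and leave the remaining sites empty. This is a cone state. Its excess charge is $-\frac12$ times the total charge of the omitted molecules, hence an integer. This proves (b).
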